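\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Cy}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dn}{\partial_\nu}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{\large\bf DETERMINING POTENTIALS AND STATIONARY MEAN FIELD GAMES FROM SEPARATED BOUNDARY MEASUREMENTS IN DIMENSIONS THREE AND HIGHER}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}{\bf ABSTRACT}\end{center}
Dirichlet data are applied on an open subset $\Gamma_D$ of the boundary of a ball in $\R^n$, $n\ge3$, and Neumann data are read on another open subset $\Gamma_N$, which may be far from the first. We prove that these data determine every bounded matrix potential of the Schr\"odinger equation as soon as the convex hulls of $\Gamma_D$ and $\Gamma_N$ intersect. The condition is sharp, since uniqueness fails when the closed convex hulls are disjoint. In particular, four arbitrarily small patches at positive distance from each other can suffice. We also prove that for an arbitrary pair $\Gamma_D,\Gamma_N$, a generic potential of any given finite smoothness is determined among all potentials of that smoothness. No knowledge of the coefficients near the boundary is assumed. As an application, we recover the discount functions and the running cost of a stationary mean field game from separated measurements, using only nonnegative densities.

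\smallskip
{\bf keywords}: Calder\'on problem; disjoint data; stationary mean field games; unique identifiability; CGO solutions.

\begin{center}\small\tableofcontents\end{center}

\section{Introduction}
\subsection{Mathematical setup and statement of main results}

Throughout, $\Omega$ is the open unit ball of $\R^n$ with $n\ge3$, and $\Gamma_D,\Gamma_N$ are nonempty open subsets of $\partial\Omega$. Our starting point is the stationary mean field game (MFG) system studied by Ding, Liu and Zheng \cite{DLZ},
\begin{equation}\label{mfg}
\begin{cases}
-\mu\Delta u+\frac12|\nabla u|^2+k(x)u=F(x,m)&\text{in }\Omega,\\
-\mu\Delta m-\dv(m\nabla u)+r(x)m=0&\text{in }\Omega,\\
u=f,\quad m=g&\text{on }\partial\Omega.
\end{cases}
\end{equation}
Here $u$ is the value function, $m\ge0$ is the density of agents, and $\mu>0$ is a known constant. The unknowns are the discount functions $k,r$ and the running cost $F$.

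\begin{defn}[Admissible class]
We write $(k,r,F)\in\mathcal A$ if $k,r\in L^\infty(\Omega)$ are nonnegative, and $z\mapsto F(\cdot,z)$ is an entire function with values in $L^\infty(\Omega)$ that is real for real $z$ and vanishes at $z=0$. We put $F^{(i)}=\partial_z^iF(\cdot,0)$.
\end{defn}

Agents are admitted and charged on $\Gamma_D$, and the response is observed on $\Gamma_N$. The measurement is thus the partial Dirichlet-to-Neumann (DN) map
\[
\mathbf\Lambda_{k,r,F}(f,g)=(\dn u,\dn m)|_{\Gamma_N},\qquad f,g\in C_c^2(\Gamma_D)\text{ small},\quad g\ge0 .
\]
We ask where the two sets must be placed for this map to determine $(k,r,F)$.

The difficulty lies in the linearized system, for which this is the Calder\'on problem with partial data. Call $q\in L^\infty(\Omega;\C^{d\times d})$ \emph{regular} if $0$ is not a Dirichlet eigenvalue of $-\Delta+q$. In that case set $\Lambda_qf=\dn u$, where $(-\Delta+q)u=0$ and $u|_{\partial\Omega}=f$. Two regular potentials have \emph{the same data} if
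\begin{equation}\label{same}
\Lambda_{q_1}f=\Lambda_{q_2}f\ \text{ on }\Gamma_N\qquad\text{for all }f\in C_c^2(\Gamma_D;\C^d).
\end{equation}
Our main result is a geometric criterion, in which $\conv$ denotes the convex hull in $\R^n$.

\begin{thm}\label{main}
{\rm(i)} Suppose that $\conv\Gamma_D\cap\conv\Gamma_N\neq\emptyset$. If two regular potentials $q_1,q_2\in L^\infty(\Omega;\C^{d\times d})$ have the same data, then $q_1=q_2$ in $\Omega$.

{\rm(ii)} If the closures of $\conv\Gamma_D$ and $\conv\Gamma_N$ are disjoint, there are distinct nonnegative scalar potentials in $C^\infty(\overline\Omega)$ with the same data.
\end{thm}

Hence, for nonempty compact sets $E_D,E_N\subset\partial\Omega$, measurements on arbitrarily small neighborhoods of $E_D$ and $E_N$ determine all potentials \emph{if and only if} $\conv E_D$ meets $\conv E_N$. For example, one may take four points on a circle and use them alternately for input and output. By Radon's theorem on convex hulls, any $n+2$ boundary patches, however small and wherever placed, can be divided into inputs and outputs that determine $q$. The number $n+2$ is optimal in this statement.

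The proof of (i) tolerates unknown gains on the two sets, and so it also identifies the exact ambiguity for the conductivity equation.

\begin{cor}\label{cond}
Suppose that $\conv\Gamma_D\cap\conv\Gamma_N\neq\emptyset$. Let $\gamma_1,\gamma_2\in C^2(\overline\Omega)$ be positive, and assume that the equations $\dv(\gamma_j\nabla u)=0$ produce the same current $\gamma_j\dn u$ on $\Gamma_N$ for every voltage in $C_c^2(\Gamma_D)$. Then $\gamma_2=w^2\gamma_1$, where $\dv(\gamma_1\nabla w)=0$, $w=c$ on $\Gamma_N$ and $w=1/c$ on $\Gamma_D$ for a constant $c>0$. In particular, $\gamma_1=\gamma_2$ if they agree on $\partial\Omega$.
\end{cor}

Our second result shows that the failure in (ii) is exceptional. For $s\ge0$, let $X^s$ be the closure of $C^\infty(\overline\Omega;\R)$ in the space $C^s(\overline\Omega)$, which is a H\"older space when $s$ is not an integer.

\begin{thm}\label{generic}
For every $s\ge0$ there is a residual set $\mathcal G^s\subset X^s$ of regular potentials with the following property. Let $\Gamma_D,\Gamma_N$ be arbitrary nonempty open sets. If $q_1\in\mathcal G^s$ and a regular $q_2\in C^s(\overline\Omega)$ have the same data, then $q_1=q_2$.
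\end{thm}

Only one of the two potentials has to be generic, and $\mathcal G^s$ does not depend on $\Gamma_D,\Gamma_N$. For the game we obtain the following.

\begin{thm}\label{game}
Let $(k_j,r_j,F_j)\in\mathcal A$, $j=1,2$, satisfy $\mathbf\Lambda_{k_1,r_1,F_1}=\mathbf\Lambda_{k_2,r_2,F_2}$. Then $(k_1,r_1,F_1)=(k_2,r_2,F_2)$ in each of the following cases:

{\rm(i)} $\conv\Gamma_D\cap\conv\Gamma_N\neq\emptyset$;

{\rm(ii)} $\Gamma_D,\Gamma_N$ are arbitrary, $k_1/\mu,\,r_1/\mu\in\mathcal G^s$, $k_2,r_2\in C^s(\overline\Omega)$, and $F_1^{(1)}=F_2^{(1)}=0$.

\noindent If the closed convex hulls are disjoint, then $\mathbf\Lambda$ is not injective on $\mathcal A$.
\end{thm}

\subsection{Background and motivation}

Mean field games go back to Lasry and Lions \cite{LL} and to Huang, Malham\'e and Caines \cite{HMC}. Identifiability results for them include \cite{LMZ,LLZ}. For \eqref{mfg}, the paper \cite{DLZ} recovers $(k,r,F)$ on a general domain when $F^{(1)}=0$. Its partial data theorem uses neighborhoods of the two faces $\{\pm\lambda\cdot\nu>0\}$, which overlap and cover the boundary, and it assumes that the coefficients are known near $\partial\Omega$. The entrances and exits of a room, like the current and voltage electrodes on a body, are small and lie apart. This is the situation considered here.

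For the Schr\"odinger equation with $n\ge3$, full data uniqueness is due to Sylvester and Uhlmann \cite{SU}. Roughly complementary input and output sets were treated by Bukhgeim and Uhlmann \cite{BU} and by Kenig, Sj\"ostrand and Uhlmann \cite{KSU}. Isakov \cite{Is} treated $\Gamma_D=\Gamma_N$ when the rest of the boundary is flat or spherical, and Kenig and Salo \cite{KS1} unified the two methods. The case $\Gamma_D=\Gamma_N$ advanced greatly in 2026. Uhlmann and Wang \cite{UW} obtained local uniqueness in dimension three, and an OpenAI preprint \cite{OAI} determines an arbitrary smooth metric from one patch. A related full data theorem for potentials on manifolds is in \cite{CJLT}. In all these results the input and output sets overlap or touch.

Uniqueness from arbitrary disjoint sets is one of the open problems listed by Kenig and Salo \cite{KS2}, who note that even its linearization was open. In the plane, Imanuvilov, Uhlmann and Yamamoto \cite{IUY} proved uniqueness for four alternating arcs by complex analysis. This is the closest predecessor of Theorem \ref{main}(i). Daud\'e, Kamran and Nicoleau \cite{DKN1,DKN2} built counterexamples on cylinders from one-dimensional isospectral potentials, and the short proof of Theorem \ref{main}(ii) adapts their mechanism. They also found the gauge that appears in Corollary \ref{cond}, with $c=1$. For disjoint data at all frequencies, see \cite{LO}. We know of no earlier theorem in dimension $n\ge3$ that recovers a general potential, at one frequency, from sets at positive distance.

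\subsection{Technical developments and discussion}

For $a\in\Gamma_D$ and $b\in\Gamma_N$ we use the limiting Carleman weight $t=\log(|x-b|/|x-a|)$ of \cite{KSU,DKSU}, with both poles \emph{on} the boundary. It turns the ball into a cylinder over a hemisphere. The transversal spectrum has gaps of fixed length, as in \cite{JK}, and this yields complex geometrical optics (CGO) solutions that vanish on the whole boundary except at one pole. We show by linear algebra that the data near $(b,a)$ determine their Neumann traces near the other pole. This takes the place of the boundary integral equation of \cite{Na}.

One pair $(a,b)$ does not determine $q$. To combine different pairs we use a mixed Green kernel $K(x,y)$, which solves the first equation in $x$ and the second in $y$. Such a kernel is the basic object of \cite{OAI}, where it is continued towards the diagonal from a region in which the coefficients agree. We have no such region. Instead, each pair gives an explicit series for $K$ on $\{t(x)<t(y)\}$. These pieces fit together, and they cover the complement of the diagonal when the convex hulls meet.

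For Theorem \ref{generic}, the first Born term shows that certain averages of $q_1-q_2$ are equicontinuous. The second Born term then shows that a small, rapidly oscillating perturbation of $q_1$ cannot be matched by any change of $q_2$, unless the two potentials agree.

We note two limits of the results. The spherical boundary is used in an essential way, so we make no claim for general domains. Also, Theorem \ref{main} does not decide the borderline case in which the convex hulls are disjoint but their closures meet. There we only have Theorem \ref{generic}.

Section \ref{sec2} treats the forward problem, Section \ref{sec3} constructs the CGO solutions and determines their traces, and Section \ref{sec4} proves the theorems. No result of the 2026 preprints is used in the proofs.

\section{Well-posedness of the forward problem}\label{sec2}

\begin{lem}\label{forward}
Let $(k,r,F)\in\mathcal A$ and $n<p<\infty$. For small real $f,g\in C^2(\partial\Omega)$, the system \eqref{mfg} has a unique small solution in $W^{2,p}(\Omega)^2$. It depends analytically on $(f,g)$, and $m\ge0$ if $g\ge0$.
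\end{lem}
\begin{proof}
Since $W^{2,p}\subset C^1$, the two equations define an analytic map from $(W^{2,p})^2$ to $(L^p)^2$. Its differential at zero is $\mu(-\Delta+q)$, where
\begin{equation}\label{matrix}
q=\frac1\mu\begin{pmatrix}k&-F^{(1)}\\0&r\end{pmatrix}.
\end{equation}
This potential is regular because it is triangular and $k,r\ge0$. So the implicit function theorem applies. The function $\rho=e^{u/\mu}m$ solves $-\mu\dv(e^{-u/\mu}\nabla\rho)+re^{-u/\mu}\rho=0$, and the maximum principle gives the sign of $m$.
\end{proof}

We use the following standard facts about $P=-\Delta+q$ with bounded $q$. Solutions belong to $W^{2,p}$ for all $p<\infty$, locally up to any open part of the boundary on which they vanish. A solution on a connected open set with zero Cauchy data on an open piece of $\partial\Omega$ is zero, by unique continuation for $|\Delta u|\le C|u|$. All pairings are bilinear, and $\int g\cdot\Lambda_qf=\int f\cdot\Lambda_{q^T}g$. The Dirichlet Green matrix of a regular potential satisfies $G_q(x,y)^T=G_{q^T}(y,x)$ and
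\begin{equation}\label{greenasy}
G_q(x,y)=c_n|x-y|^{2-n}(I+o(1))\qquad\text{as }x\to y\in\Omega .
\end{equation}
We write $u\otimes v$ for the kernel $u(x)v(y)^T$.

\section{Complex geometrical optics solutions with boundary poles}\label{sec3}
\subsection{Reduction to a cylinder}

Fix distinct $a,b\in\partial\Omega$. Let $\Theta$ be a M\"obius map of $\Omega$ onto $\{z_n>0\}$ with $\Theta(b)=0$, $\Theta(a)=\infty$ and $|\Theta(x)|=|x-b|/|x-a|$. Writing $\Theta=e^t\omega$ identifies $\Omega$ with $\Cy=\R\times S_+$, where $S_+$ is the open upper hemisphere. The point $b$ is the end $t=-\infty$, and $a$ is the end $t=+\infty$. The Euclidean metric is $\varrho^2(dt^2+d\omega^2)$, where
\[
\varrho=\frac{|x-a||x-b|}{|a-b|},\qquad \varrho\cosh t=\frac{|x-a|^2+|x-b|^2}{2|a-b|}\in C^\infty(\overline\Omega).
\]
Multiplying solutions by $\varrho^{(n-2)/2}$ turns $-\Delta+q$ into
\[
L=L_0+Q,\qquad L_0=-\partial_t^2-\Delta_\omega+\tfrac{(n-2)^2}4,\qquad Q=\varrho^2q ,
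\]
and
\[
\|Q\|_*:=\|Q\cosh^2t\|_{L^\infty}\le C\|q\|_{L^\infty}.
\]
The Green matrix is multiplied by $(\varrho(x)\varrho(y))^{(n-2)/2}$, and we still denote it by $G$. Unless boundary values are specified, solutions on $\Cy$ vanish on $\partial\Cy$.

The Dirichlet eigenvalues of $-\Delta_\omega+(n-2)^2/4$ on $S_+$ are $\lambda_l^2$, where
\[
\lambda_l=l+\tfrac{n-2}2,\qquad l\ge1 .
\]
The eigenspace $\HH_l$ consists of the $\C^d$-valued spherical harmonics of degree $l$ that are odd in $\omega_n$. Its dimension is $O(l^{n-2})$, and $Y\mapsto\dn Y$ is injective on it. Let $\Pi_l$ be the projection onto $\HH_l$. Sums over $Y$ always run over a real orthonormal basis of $\HH_l$. Put
\[
\tau_l=l+\tfrac{n-1}2\quad(l\ge0),\qquad L^2_\tau=e^{\tau t}L^2,\qquad H^2_\tau=e^{\tau t}(H^2\cap H^1_0)(\Cy).
\]
Thus $\tau_{l-1}=\lambda_l-\frac12$ and $\tau_l=\lambda_l+\frac12$.

\begin{lem}\label{free}
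If $\tau\notin\{\pm\lambda_l:l\ge1\}$, then $L_0:H^2_\tau\to L^2_\tau$ has an inverse $R_\tau$. Two such inverses agree on their common domain if no $\pm\lambda_l$ lies between the weights, while
\begin{equation}\label{jump}
(R_{\tau_{l-1}}-R_{\tau_l})H=\frac{e^{\lambda_lt}}{2\lambda_l}\int_\R e^{-\lambda_lt'}\Pi_lH(t')\,dt' .
\end{equation}
For $\tau=\pm\tau_l$, with $C$ independent of $l$,
\begin{equation}\label{carl}
\|R_\tau H\|_{L^2_\tau}+\sup_te^{-\tau t}\|R_\tau H(t)\|_{L^2(S_+)}\le C|\tau|^{-1}\|H\|_{L^2_\tau}.
\end{equation}
\end{lem}
\begin{proof}
After a Fourier transform in $t$, the operator $e^{-\tau t}L_0e^{\tau t}$ acts on $\HH_i$ as multiplication by $\lambda_i^2-(\tau+\ii\xi)^2$. For fixed $\tau$ its modulus is comparable to $\lambda_i^2+\xi^2$, which gives invertibility. For $\tau=\pm\tau_l$, factoring gives
\begin{equation}\label{symbol}
|\lambda_i^2-(\tau+\ii\xi)^2|\ge\tfrac12|\tau|\langle\xi\rangle ,\qquad \langle\xi\rangle=(1+|\xi|^2)^{1/2}.
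\end{equation}
Now \eqref{carl} follows from Plancherel's theorem and the Cauchy--Schwarz inequality. On $\HH_l$, with $\lambda=\lambda_l$, the kernel of $R_\tau$ is $e^{-\lambda|t-t'|}/2\lambda$ if $|\tau|<\lambda$, and $(e^{-\lambda|t-t'|}-e^{\pm\lambda(t-t')})/2\lambda$ if $\pm\tau>\lambda$. This proves the remaining claims.
\end{proof}

The next lemma is a simple case of the asymptotics of \cite{Ko}. It has a symmetric version at $t=+\infty$.

\begin{lem}\label{asy}
Let $Lu=0$ near $t=-\infty$. The following statements hold near that end.

{\rm(i)} If $u\in L^2$, then $u\in H^2_{\tau_0}$. If $u\in L^2_{\tau_{l-1}}$, then $u-e^{\lambda_lt}Y\in H^2_{\tau_l}$ for some $Y\in\HH_l$.

{\rm(ii)} If $u\in L^2$ and $\dn u\in L^2_{\tau_l}(\partial\Cy)$, then $u\in H^2_{\tau_l}$.
\end{lem}
\begin{proof}
Let $u\in L^2_\sigma$, and let $\chi(t)$ be a cutoff to the end. Local elliptic estimates give $\chi u\in H^2_\sigma$. Since $\|Q\|_*<\infty$, we have $L_0(\chi u)\in L^2_\sigma\cap L^2_{\sigma+2}$. Write $\chi u=R_\sigma L_0(\chi u)$ and raise the weight by Lemma \ref{free}, in several steps if necessary. This proves (i). For (ii), apply (i) successively in the degrees $i=1,\dots,l$. Each leading term vanishes, since $e^{\lambda_it}\dn Y\in L^2_{\tau_i}$ forces $Y=0$.
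\end{proof}

We call $u$ \emph{regular at $b$} if $u\in L^2$ near $t=-\infty$. This holds exactly when the corresponding solution in $\Omega$ is $H^1$, and hence $C^1$, near $b$. Regularity at $a$ is defined in the same way.

\subsection{Construction of CGO solutions}

By \eqref{carl} there is $l_0$, depending only on a bound for $\|Q\|_\infty$, such that for $\tau=\pm\tau_l$ and $l\ge l_0$ the operator $L:H^2_\tau\to L^2_\tau$ has the inverse $R^Q_\tau=R_\tau(I+QR_\tau)^{-1}$. This inverse also satisfies \eqref{carl}, and its transpose is $R^{Q^T}_{-\tau}$. For $l>l_0$ and $Y\in\HH_l$, define
\begin{equation}\label{cgo}
\begin{aligned}
u_Y&=(I-R^Q_{\tau_{l-1}}Q)\,e^{\lambda_lt}Y=e^{\lambda_lt}(Y+\psi_Y),\\
v_Y&=(I-R^{Q^T}_{-\tau_l}Q^T)\,e^{-\lambda_lt}Y=e^{-\lambda_lt}(Y+\tilde\psi_Y).
\end{aligned}
\end{equation}
Then $Lu_Y=0$ and $L^Tv_Y=0$. Both $\psi=\psi_Y$ and $\psi=\tilde\psi_Y$ satisfy
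\begin{equation}\label{rem}
\|e^{t/2}\psi\|_{L^2(\Cy)}+\sup_te^{t/2}\|\psi(t)\|_{L^2(S_+)}\le Cl^{-1}\|Y\|.
\end{equation}

Let $\mathcal U_l$ be the space of solutions of $Lu=0$ on $\Cy$ that are regular at $b$ and lie in $L^2_{\tau_l}$ near $+\infty$. Let $\mathcal V_l$ be the space of solutions of $L^Tv=0$ that are regular at $a$ and lie in $L^2_{-\tau_l}$ near $-\infty$.

\begin{lem}\label{expand}
Let $q$ be regular and $l\ge l_0$.

{\rm(i)} The spaces $\mathcal U_l$ and $\mathcal V_l$ are finite dimensional. If $u\in\mathcal U_l$ and $\dn u\in L^2_{\tau_l}$ near $-\infty$, then $u=0$. If $v\in\mathcal V_l$ and $\dn v\in L^2_{-\tau_l}$ near $+\infty$, then $v=0$.

{\rm(ii)} On functions with bounded support, $E_l:=G-R^Q_{\tau_l}$ has a kernel in $\mathcal U_l\otimes\mathcal V_l$. For $l>l_0$,
\begin{equation}\label{incr}
E_l-E_{l-1}=\frac1{2\lambda_l}\sum_Yu_Y\otimes v_Y .
\end{equation}

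{\rm(iii)} As $l\to\infty$, $E_l\to G$ in distributions on $\{t(x)<t(y)\}$.
\end{lem}
\begin{proof}
By Lemma \ref{asy}, an element of $\mathcal U_l$ lies in $H^2_{\tau_l}(\Cy)$ if finitely many leading coefficients vanish, and also if $\dn u\in L^2_{\tau_l}$ near $-\infty$. It is then zero, because $L$ is injective on that space. The same argument applies to $\mathcal V_l$, and (i) follows.

The range of $E_l$ lies in $\mathcal U_l$, and that of its transpose lies in $\mathcal V_l$. So its kernel is in $\mathcal U_l\otimes\mathcal V_l$. With $\sigma=\tau_{l-1}$ and $\tau=\tau_l$, the resolvent identities give
\[
R^Q_\sigma-R^Q_\tau=(I-R_\sigma^QQ)(R_\sigma-R_\tau)(I-QR^Q_\tau).
\]
All terms are defined, since $Q$ maps $L^2_\sigma+L^2_\tau$ into $L^2_\sigma\cap L^2_\tau$. Inserting \eqref{jump} gives \eqref{incr}. Finally, for $t_1<t_2$, the norm of $R^Q_{\tau_l}$ from $L^2(t>t_2)$ to $L^2(t<t_1)$ is at most $Ce^{-\tau_l(t_2-t_1)}$. This proves (iii).
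\end{proof}

\subsection{Determination of the boundary traces}

Let $q_1,q_2$ be regular. We use an index $j=1,2$ for the associated objects and take a common $l_0$. In place of \eqref{same} we assume only that
\begin{equation}\label{gain}
\Lambda_{q_1}f=\beta\,\Lambda_{q_2}(\alpha f)\ \text{ on }\Gamma_N\setminus\supp f,\qquad f\in C_c^2(\Gamma_D;\C^d),
\end{equation}
for some positive scalar functions $\alpha\in C^2(\Gamma_D)$ and $\beta\in C^2(\Gamma_N)$. Let $a\in\Gamma_D$ and $b\in\Gamma_N$ be distinct. Choose $T>0$ so large that
\[
\Sigma_a=\partial\Cy\cap\{t>T\},\qquad\Sigma_b=\partial\Cy\cap\{t<-T\}
\]
are relatively compact in $\Gamma_D$ and $\Gamma_N$ respectively. The relation \eqref{gain} keeps its form on the cylinder, because away from $\supp f$ each DN map is only multiplied on both sides by powers of $\varrho$.

\begin{lem}\label{trace}
Assume \eqref{gain}. For $l\ge l_0$,
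\begin{equation}\label{trE}
\partial_{\nu_x}\partial_{\nu_y}E^1_l=\beta(x)\alpha(y)\,\partial_{\nu_x}\partial_{\nu_y}E^2_l\qquad\text{on }\Sigma_b\times\Sigma_a .
\end{equation}
For $l>l_0$ and $Y\in\HH_l$,
\begin{equation}\label{truv}
\dn u^1_Y=\alpha(a)\,\beta\,\dn u^2_Y\ \text{ on }\Sigma_b,\qquad \alpha(a)\,\dn v^1_Y=\alpha\,\dn v^2_Y\ \text{ on }\Sigma_a .
\end{equation}
\end{lem}
\begin{proof}
Let $\Phi_1$ and $\Phi_2$ be the finite rank operators on $C_c^2(\Sigma_a)$ whose kernels are the two sides of \eqref{trE}. Put $\mathcal X=L^2_{\tau_l}(\Sigma_b)$ and $\mathcal Y=L^2_{-\tau_l}(\Sigma_a)$. By Lemma \ref{expand}(i),
\begin{equation}\label{transv}
\operatorname{ran}\Phi_j\cap\mathcal X=\{0\},\qquad\operatorname{ran}\Phi_j^T\cap\mathcal Y=\{0\}.
\end{equation}
Extend $f\in C_c^2(\Sigma_a)$ to $\tilde f\in C_c^2(\overline\Cy)$. By Green's formula,
\[
\tilde f-R^Q_{\tau_l}L\tilde f=(\tilde f-GL\tilde f)+\int_{\Sigma_a}\partial_{\nu_y}E_l(\cdot,y)f(y)\,dS(y)
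\]
for either potential. The normal derivative of the left side on $\Sigma_b$ lies in $\mathcal X$. The first term on the right is the ordinary solution with boundary value $f$. Use this identity with $f$ for $q_1$ and with $\alpha f$ for $q_2$. Then \eqref{gain} gives $\operatorname{ran}(\Phi_1-\Phi_2)\subset\mathcal X$. The transpose of \eqref{gain} gives in the same way $\operatorname{ran}(\Phi_1-\Phi_2)^T\subset\mathcal Y$.

If $\Phi_1f=0$, then $\Phi_2f\in\mathcal X$, so $\Phi_2f=0$ by \eqref{transv}. The converse holds too. Thus $\Phi_1$ and $\Phi_2$ have the same null space, and since they have finite rank, their transposes have the same range. The range of $(\Phi_1-\Phi_2)^T$ lies both in this space and in $\mathcal Y$, so it is zero. This proves \eqref{trE}.

Subtracting two consecutive cases of \eqref{trE}, we get
\[
\sum_Y\dn u^1_Y\otimes\dn v_Y^1=\sum_Y\beta\,\dn u^2_Y\otimes\alpha\,\dn v^2_Y .
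\]
By \eqref{cgo} and $|\alpha-\alpha(a)|\le Ce^{-t}$, we have, modulo $\mathcal Y$,
\[
\dn v_Y^1\equiv e^{-\lambda_lt}\dn Y,\qquad\alpha\,\dn v^2_Y\equiv\alpha(a)e^{-\lambda_lt}\dn Y .
\]
The functions $e^{-\lambda_lt}\dn Y$ are linearly independent modulo $\mathcal Y$, which gives the first identity in \eqref{truv}. The $u_Y^2$ are independent, by their leading terms at $+\infty$, and so are their traces, by unique continuation. The second identity follows.
\end{proof}

\section{Recovery of potentials and of multiple parameters}\label{sec4}
\subsection{Proof of Theorem \ref{main} and Corollary \ref{cond}}

In Steps I--IV we assume \eqref{gain} and that the convex hulls meet. We prove that $q_1=q_2$, $\beta\equiv c$ and $\alpha\equiv1/c$ for a constant $c$.

\medskip
\noindent\textbf{Step I.} We construct a mixed kernel for each pair of distinct points $a\in\Gamma_D$, $b\in\Gamma_N$. Write $E^1_{l_0}=\sum_iu_i^1\otimes v_i^1$ with both families linearly independent. Neumann traces on $\Sigma_b$ or $\Sigma_a$ determine solutions. So \eqref{trE} shows that $E^2_{l_0}=\sum_iu_i^2\otimes v_i^2$, where $u_i^2\in\mathcal U^2_{l_0}$ and $v_i^2\in\mathcal V^2_{l_0}$ satisfy
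\[
\dn u_i^1=\beta\,\dn u_i^2\ \text{ on }\Sigma_b,\qquad\dn v_i^1=\alpha\,\dn v_i^2\ \text{ on }\Sigma_a .
\]
On $D_{ab}=\{(x,y):t(x)<t(y)\}$ define
\begin{equation}\label{K}
K_{ab}=\sum_iu_i^1\otimes v_i^2+\frac1{\alpha(a)}\sum_{l>l_0}\frac1{2\lambda_l}\sum_Yu^1_Y\otimes v^2_Y .
\end{equation}
For fixed $t_1<t_2$, the estimate \eqref{rem} gives
\[
\|u^j_Y\|_{L^2(t<t_1)}\le Ce^{\lambda_lt_1},\qquad\|v^j_Y\|_{L^2(t>t_2)}\le Ce^{-\lambda_lt_2}.
\]
Hence \eqref{K} converges in $L^2(\{t<t_1\}\times\{t>t_2\})$. By elliptic estimates it also converges locally uniformly, with first derivatives, up to the boundary. The same holds for the expansions of $G_1$ and $G_2$ given by Lemma \ref{expand}.

Divide by $(\varrho(x)\varrho(y))^{(n-2)/2}$ to return to $\Omega$, and put $P_j=-\Delta+q_j$. The columns of $K_{ab}$ solve $P_1u=0$ in $x$, and its rows solve $P_2^Tv=0$ in $y$. They vanish on $\partial\Omega$ and are regular at $x=b$ and at $y=a$. Comparing the series term by term with the help of \eqref{truv}, we find on $D_{ab}$ that
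\begin{equation}\label{Ktrace}
\partial_{\nu_x}K_{ab}=\beta(x)\,\partial_{\nu_x}G_2\quad(x\in\Sigma_b),\qquad\alpha(y)\,\partial_{\nu_y}K_{ab}=\partial_{\nu_y}G_1\quad(y\in\Sigma_a).
\end{equation}

\medskip
\noindent\textbf{Step II.} We glue these kernels. Consider first $K_{ab}$ and $K_{a'b}$, and fix $y\in\Omega$. The slices of $D_{ab}$ and $D_{a'b}$ at $y$ are half-spaces for the hyperbolic metric of $\Omega$. Their intersection is geodesically convex, hence connected, and it contains all points of $\Omega$ near $b$. By \eqref{Ktrace} the two kernels have the same Cauchy data near $b$. So they agree on $D_{ab}\cap D_{a'b}$. In the same way $K_{a'b}=K_{a'b'}$ on $D_{a'b}\cap D_{a'b'}$.

Now let $(x,y)\in D_{ab}\cap D_{a'b'}$ and put $\rho(z)=|x-z|/|y-z|$. Membership means that $\rho(b)<\rho(a)$ and $\rho(b')<\rho(a')$. We may assume $\rho(b)\le\rho(b')$. Then $\rho(b)<\rho(a')$, so $a'\ne b$ and $(x,y)\in D_{a'b}$. Consequently
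\[
K_{ab}(x,y)=K_{a'b}(x,y)=K_{a'b'}(x,y).
\]
Thus the kernels define a single function $K$ on the union of the sets $D_{ab}$.

We claim that this union contains every $(x,y)$ with $y\in\Omega$ and $x\in\overline\Omega\setminus\{y\}$. Two nonempty open subsets of the sphere have disjoint convex hulls exactly when they lie in complementary open caps, and this property is invariant under M\"obius automorphisms of $\Omega$. The cross ratio $\rho(b)/\rho(a)$ is invariant as well. So we may take $y=0$, and then $(x,0)\in D_{ab}$ means $x\cdot(a-b)<0$. If this failed for all pairs, a hyperplane normal to $x$ would place $\Gamma_D$ and $\Gamma_N$ in complementary closed caps. Being open, they would lie in the open caps, contrary to the hypothesis. This proves the claim.

Since $\nabla t(0)=a-b$, the same argument shows that for every $y\in\Omega$ and every unit vector $e$, some pair satisfies
\begin{equation}\label{direction}
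e\cdot\nabla t(y)<0 .
\end{equation}
In particular $K(\cdot,y)$ solves $P_1u=0$ in $\Omega\setminus\{y\}$, is $C^1$ up to $\partial\Omega$, and vanishes there. The symmetric statements hold for $K(x,\cdot)$.

\medskip
\noindent\textbf{Step III.} We show that for fixed $y\in\Omega$,
\begin{equation}\label{sing}
|K(x,y)|=o(|x-y|^{1-n})\qquad\text{as }x\to y.
\end{equation}
Put $\delta=|x-y|$. By \eqref{direction} and compactness, there are $c_0>0$ and finitely many pairs with the following property. For small $\delta$, one of these pairs has a level $t_*$ such that $t<t_*$ on $B_x=B(x,c_0\delta)$ and $t>t_*$ on $B_y=B(y,c_0\delta)$. We work in the cylinder of that pair and estimate $K$ as an operator from $L^2(B_y)$ to $L^2(B_x)$.

The Green kernel of $L_0$ is $G_0=\sum_l(2\lambda_l)^{-1}e^{-\lambda_l|t-t'|}\Pi_l$. It is $O(\delta^{2-n})$ on $B_x\times B_y$, so its norm is $O(\delta^2)$. Apart from finitely many bounded kernels, $\alpha(a)K-G_0$ is the sum over $l>l_0$ of
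\[
\frac{e^{\lambda_l(t-t_*)}\,e^{-\lambda_l(t'-t_*)}}{2\lambda_l}\sum_Y\Big[\psi^1_Y\otimes Y+(Y+\psi^1_Y)\otimes\tilde\psi^2_Y\Big],
\]
where $t$ and $t'$ refer to the first and the second variable. Both exponentials are at most $1$. Each ball lies in a slab of width $C\delta$. So by \eqref{rem}, as maps from $\HH_l$ to $L^2$ of either ball, $Y\mapsto Y$ has norm at most $C\delta^{1/2}$, while $Y\mapsto\psi^1_Y$ and $Y\mapsto\tilde\psi^2_Y$ have norm at most $C\delta^{1/2}/l$. The $l$-th term therefore has norm at most $C\delta/l^2$. Its norm is also at most $C_l\delta^n$, because its kernel is locally bounded. By dominated convergence,
\[
\|K\|_{L^2(B_y)\to L^2(B_x)}=o(\delta).
\]
A solution $w$ on either ball is bounded at the center by $C\delta^{-n/2}\|w\|_{L^2}$. Applying this in each variable proves \eqref{sing}.

\medskip
\noindent\textbf{Step IV.} By \eqref{sing}, $K(\cdot,y)$ is integrable, and $P_1K(\cdot,y)$ is a distribution supported at $y$. Let $\phi$ be a test function with $\phi(y)=0$, and let $\chi_\delta$ be a standard cutoff to $B(y,\delta)$. Then $|P_1^T(\chi_\delta\phi)|\le C/\delta$ and $\int_{B(y,\delta)}|K|\,dx=o(\delta)$. So the distribution annihilates $\phi$, and it equals $c(y)\delta_y$ for some matrix $c(y)$. Since $q_1$ is regular, $K(x,y)=G_1(x,y)c(y)$. The same reasoning in the other variable gives a matrix $\tilde c(x)$ with
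\begin{equation}\label{GG}
G_1(x,y)c(y)=K(x,y)=\tilde c(x)G_2(x,y),\qquad x\ne y.
\end{equation}
By \eqref{greenasy}, $G_2(x,y)$ is invertible for nearby distinct points. Solving \eqref{GG} for $\tilde c$ shows that $\tilde c\in W^{2,p}_{\rm loc}$, and letting $x\to y$ shows that $\tilde c=c$. Apply \eqref{GG} to $P_2\phi$ with $\phi\in C_c^\infty(\Omega)$. We obtain $cP_2\phi=P_1(c\phi)$, that is,
\[
2\nabla c\cdot\nabla\phi+(\Delta c+cq_2-q_1c)\phi=0 .
\]
Hence $c$ is constant and $q_1c=cq_2$.

Let $b\in\Gamma_N$. By \eqref{Ktrace} and continuity, $(c-\beta(b)I)\,\partial_{\nu_x}G_2(b,y)=0$ for all $y\in\Omega$. Therefore $(c-\beta(b)I)\,\dn w(b)=0$ whenever $w=G_2H$ with $H\in C_c^\infty(\Omega)$. By density this holds for every $w\in W^{2,p}\cap H^1_0$, $p>n$. So $c=\beta(b)I$, and likewise $\alpha(a)c=I$ for all $a\in\Gamma_D$. In particular $q_1=q_2$, which proves Theorem \ref{main}(i).

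For Corollary \ref{cond}, put $q_j=\Delta\sqrt{\gamma_j}/\sqrt{\gamma_j}$ and $w=\sqrt{\gamma_2/\gamma_1}$. Away from $\supp f$, the current equals $\sqrt{\gamma_j}\,\Lambda_{q_j}(\sqrt{\gamma_j}f)$. So \eqref{gain} holds with $\alpha=w|_{\Gamma_D}$ and $\beta=w|_{\Gamma_N}$. The identity $q_1=q_2$ is equivalent to $\dv(\gamma_1\nabla w)=0$, and the corollary follows.

\medskip
\noindent\textbf{Step V.} To prove (ii), let $e$ be a unit vector with $\sup_{\Gamma_N}x\cdot e<\inf_{\Gamma_D}x\cdot e$. Use the cylinder with $a=e$ and $b=-e$. On $\partial\Omega$, the function $t$ increases with $x\cdot e$. So $\Gamma_N\subset\{t<t_1\}$ and $\Gamma_D\subset\{t>t_2\}$ for some $t_1<t_2$. Take a nonzero $0\le V\in C_c^\infty((t_1,t_2))$, and put $q_\sigma=\varrho^{-2}V(t-\sigma)$ for small $|\sigma|$.

Let $\phi_\pm$ solve $-\phi''+(\lambda_l^2+V)\phi=0$ with $\phi_\pm=e^{\mp\lambda_lt}$ near $\pm\infty$, and let $\mathcal W_l=\phi_-'\phi_+-\phi_-\phi_+'>0$. The corresponding solutions for $V(\cdot-\sigma)$ are $e^{\mp\lambda_l\sigma}\phi_\pm(t-\sigma)$, and they have the same Wronskian. For $t<t_1$ and $t'>t_2$, the Green kernel of $q_\sigma$ is therefore $\sum_l\mathcal W_l^{-1}e^{\lambda_l(t-t')}\Pi_l$, independently of $\sigma$. Extend $f\in C_c^2(\Gamma_D)$ to $\tilde f\in C^2(\overline\Omega)$ supported in $\{t>t_2\}$. The solution $\tilde f+G_{q_\sigma}\Delta\tilde f$ does not depend on $\sigma$ near $\Gamma_N$, so all the $q_\sigma$ have the same data. \qed

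\subsection{Proof of Theorem \ref{generic}}

In this subsection $d=1$. Fix distinct $a\in\Gamma_D$ and $b\in\Gamma_N$. For two regular potentials with the same data, write $W=Q_1-Q_2$.

We use Gaussian beams on the sphere. If the real and imaginary parts of $\zeta\in\C^n$ are orthonormal, let $Z_\zeta$ be the positive multiple of $(\zeta\cdot\omega)^l$ with norm one in $L^2(S^{n-1})$. As $l\to\infty$, the measure $|Z_\zeta|^2d\omega$ converges weakly to normalized arc length on the great circle $|\zeta\cdot\omega|=1$. If $\zeta^*$ is obtained from $\zeta$ by changing the sign of the last coordinate, then
\[
Y_\zeta:=Z_\zeta-Z_{\zeta^*}\in\HH_l .
\]

\noindent\textbf{Step I.} We first prove that for $l>l_0$ and $Y,Y'\in\HH_l$,
\begin{equation}\label{aless}
\int_\Cy W\,(Y+\psi^1_Y)(Y'+\tilde\psi^2_{Y'})=0 .
\end{equation}
The function $w=u_Y^1-u^2_Y$ lies in $H^2_{\tau_{l-1}}$. By Lemma \ref{asy}, $u_Y^j-e^{\lambda_lt}Y_j\in H^2_{\tau_l}$ near $-\infty$ for some $Y_j\in\HH_l$, and \eqref{truv} forces $Y_1=Y_2$. So $w\in H^2_{\tau_{l-1}}\cap H^2_{\tau_l}$. Since $v^2_{Y'}\in H^2_{-\tau_{l-1}}+H^2_{-\tau_l}$, integration by parts gives $\int v^2_{Y'}(L_0+Q_2)w=0$. This is \eqref{aless}.

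Let $A(\omega)=\int W\,dt$, extended to $S^{n-1}$ as an even function of $\omega_n$. By \eqref{aless} and \eqref{rem}, $\int A|Y_\zeta|^2\to0$. For almost every $\zeta$ the circles of $\zeta$ and $\zeta^*$ are distinct, so $\int|Z_\zeta Z_{\zeta^*}|\to0$ and hence $\int A|Z_\zeta|^2\to0$. On the other hand, $\int A|Z_\zeta|^2$ converges in $L^1(d\zeta)$ to the mean of $A$ over the circle of $\zeta$. This is clear for continuous $A$, and it extends by density, because all these averages are uniformly bounded from $L^1(S^{n-1})$ to $L^1(d\zeta)$.

So $A$ has mean zero over almost every great circle. By Funk's theorem, a continuous function with mean zero over all great circles is odd \cite[Ch.~III]{He}. Applying this to convolutions of $A$ over $SO(n)$, we get $A(-\omega)=-A(\omega)$ almost everywhere. The square of an element of $\HH_l$ is even, so
\begin{equation}\label{born1}
\int_\Cy WY^2=0\qquad\text{for all }Y\in\HH_l .
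\end{equation}

\medskip
\noindent\textbf{Step II.} We vary $b$ to obtain compactness. Put $\widetilde W(e^t\omega)=e^{-2t}W(t,\omega)$ and extend it evenly in $z_n$. This is the difference of the two potentials in the half-space model, and $|\widetilde W(z)|\le4\|W\|_*\langle z\rangle^{-4}$. Up to a dilation, moving $b$ within $\Gamma_N$ just moves the center of the polar coordinates. So there is $\delta_0>0$, depending only on $\Gamma_N$, $a$ and $b$, such that Step I gives
\[
\int_\R\widetilde W\big((z',0)+\rho\omega\big)\,|\rho|\,d\rho=0\qquad\text{for }|z'|<\delta_0\text{ and almost every }\omega .
\]
For $(y,\sigma)\in\R^{n-1}\times\R$ set $h(y,\sigma)=|\sigma|^{-3}\widetilde W(y/\sigma,1/\sigma)$. Then $|h|\le4\|W\|_*\langle\sigma\rangle^{-3}$, and the last identity becomes
\begin{equation}\label{xray}
\int_\R h(y+\sigma z',\sigma)\,d\sigma=0\qquad\text{for }|z'|<\delta_0\text{ and almost every }y .
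\end{equation}
As in limited angle tomography, it follows that
\begin{equation}\label{cone}
\hat h(\eta,\xi)=0\quad\text{on the cone }|\xi|<\delta_0|\eta| .
\end{equation}
Indeed, let $\hat\Psi\in C_c^\infty(\{|\xi|<\delta_0\,e\cdot\eta\})$ for a unit vector $e$. Substituting $\xi=-\rho\,e\cdot\eta$ in the inversion formula gives $\Psi(y,\sigma)=\int_{-\delta_0}^{\delta_0}\Psi_\rho(y-\sigma\rho e)\,d\rho$, with a bounded family of Schwartz functions $\Psi_\rho$. So $\int h\Psi=0$ by \eqref{xray}.

Let $\mathcal N$ be the space of all functions $W$ with $\|W\|_*<\infty$ that satisfy \eqref{cone}. It is stable under weighted averages over rotations fixing $e_n$. We claim that for $\phi_0\in L^1(\R)$ and $M>0$, the functions
\begin{equation}\label{avg}
W_{\phi_0}(\omega)=\int_\R W(t,\omega)\phi_0(t)\,dt,\qquad W\in\mathcal N,\quad\|W\|_*\le M,
\end{equation}
have representatives that are equicontinuous on compact subsets of $S_+$.

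If $\chi$ is a Schwartz function with $\supp\hat\chi\subset[-R,R]$, then $\int h(y,\sigma)\chi(\sigma)\,d\sigma$ is bounded and, by \eqref{cone}, has spectrum in $|\eta|\le R/\delta_0$. By Bernstein's inequality it is Lipschitz, uniformly in $W$. For $\omega=(y,1)/\langle y\rangle$ we have
\[
W_{\phi_0}(\omega)=\langle y\rangle^2\int_0^\infty h(y,\sigma)\,\phi_0\big(\log(\langle y\rangle/\sigma)\big)\,d\sigma .
\]
If $\phi_0\in C_c(\R)$, the last factor depends continuously on $y$ in $L^1(d\sigma)$. On compact sets of $y$ it is therefore a uniform limit, in $L^1(d\sigma)$, of finite sums $\sum_i\vartheta_i(y)\chi_i(\sigma)$ with $\vartheta_i$ continuous and $\chi_i$ as above. This proves the claim for $\phi_0\in C_c$, and the general case follows by density.

\medskip
\noindent\textbf{Step III.} We prepare the second Born term. Choose orthonormal vectors $e_1,e_2\perp e_n$ and $0<\kappa<1$, and put
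\[
\zeta=e_1+\ii\big(\kappa e_2+\sqrt{1-\kappa^2}\,e_n\big),\qquad Z=Z_\zeta,\qquad Y=Y_\zeta,\qquad\lambda=\lambda_l .
\]
Define
\[
SH=2\lambda e^{-\lambda t}R_{\tau_{l-1}}(e^{\lambda t}H),\qquad\tilde SH=2\lambda e^{\lambda t}R_{-\tau_l}(e^{-\lambda t}H).
\]
These operators act on $L^2_{-1/2}$, their transposes act on $L^2_{1/2}$, and all four commute with rotations fixing $e_n$. By \eqref{symbol}, after removal of the weight they are Fourier multipliers in $t$ whose operator-valued symbols have norm at most $C\langle\xi\rangle^{-1}$, uniformly in $l$. We need three facts as $l\to\infty$.

\smallskip
(a) \emph{Let $D=-\ii(\omega_1\partial_2-\omega_2\partial_1)$ generate the rotations of the $(e_1,e_2)$-plane. Up to an exponentially small error, $Y$ has only $D$-frequencies larger than $\kappa l/2$.}

Indeed, $e^{-\sigma D}(\zeta\cdot\omega)=\zeta_\sigma\cdot\omega$, where $\zeta_\sigma\cdot\zeta_\sigma=0$ and $|\zeta_\sigma|=(\cosh\sigma-\kappa\sinh\sigma)|\zeta|$. Thus $\|e^{-\sigma D}Z\|=(\cosh\sigma-\kappa\sinh\sigma)^l$. The part of $Z$ with frequencies at most $\kappa l/2$ has norm at most $e^{\sigma\kappa l/2}$ times this number, which is exponentially small for a small fixed $\sigma>0$. The same holds for $Z_{\zeta^*}$.

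\smallskip
(b) \emph{Let $H_l\in\mathcal N$ be bounded in $\|\cdot\|_*$ and tend to zero in distributions. Then each of $S,\tilde S,S^T,\tilde S^T$, applied to $H_lY$, tends to zero in norm.}

The functions $\int e^{\pm t/2-\ii\xi t}H_l\,dt$ are bounded uniformly in $\xi$ and $l$. For fixed $\xi$ they tend to zero locally uniformly on $S_+$, by truncation in $t$ and the equicontinuity of \eqref{avg}. The limit of $|Y|^2d\omega$ gives no mass to the equator, so their products with $Y$ tend to zero in $L^2(S_+)$. Since $\langle\xi\rangle^{-2}$ is integrable, (b) follows by dominated convergence.

\smallskip
For the third fact, let $\theta=\arg(\zeta\cdot\omega)$, which is smooth on $O=\{\omega_2>0,\ \omega_n>0\}$. Let $\partial_\theta$ be the generator of rotations in the plane of $\zeta$, so that $\partial_\theta\theta=1$. Take a real function $\phi=\phi_0(t)\phi_1(\omega)$ with $\phi_0\in C_c^\infty(\R)$ and $\phi_1\in C_c^\infty(O)$, and put
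\[
V_l=2\cos(2l\theta)\,(\partial_t^2+\partial_\theta^2)\phi .
\]

(c) \emph{We have $(S+\tilde S)(V_lY)=-2\ii\,(\partial_\theta\phi)\,\overline Z+o(1)$ in $L^2_{-1/2}$.}

On $\supp\phi$ the function $Z_{\zeta^*}$ is exponentially small, so
\[
V_lY=(\overline Z+e^{2\ii l\theta}Z)\,(\partial_t^2+\partial_\theta^2)\phi+o(1).
\]
On the circle where $Z$ concentrates, $\nabla|\zeta\cdot\omega|=0$ and $\nabla\theta=\partial_\theta$ has length one. Hence, for $\chi\in C_c^\infty(\R\times O)$ and with errors measured in $L^2$,
\begin{align*}
e^{\mp\lambda t}L_0(e^{\pm\lambda t}\chi\overline Z)&=-2\lambda\,\overline Z\,(\pm\partial_t-\ii\partial_\theta)\chi+o(l),\\
e^{\mp\lambda t}L_0(e^{\pm\lambda t}\chi e^{2\ii l\theta}Z)&=8l^2\chi e^{2\ii l\theta}Z+o(l^2).
\end{align*}
The second line shows that $S$ and $\tilde S$ map $\chi e^{2\ii l\theta}Z$ to $o(1)$. The first line, with $\chi=(\pm\partial_t+\ii\partial_\theta)\phi$, shows that they map $\overline Z(\partial_t^2+\partial_\theta^2)\phi$ to $-\overline Z(\pm\partial_t+\ii\partial_\theta)\phi+o(1)$, the upper sign belonging to $S$. Adding the two proves (c).

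\medskip
\noindent\textbf{Step IV.} Let $\gamma(\theta)=\cos\theta\operatorname{Re}\zeta+\sin\theta\operatorname{Im}\zeta$, and define on $\mathcal N$ the functional
\[
\mathcal L(W)=\int_0^\pi W_{\phi_0}(\gamma(\theta))\,\frac{d}{d\theta}\phi_1(\gamma(\theta))\,d\theta .
\]
For $M\ge1$, let $\mathcal E$ be the set of regular $q_1\in X^s$ for which some regular $q_2$ with the same data satisfies $\|q_2\|_{C^s}\le M$ and $|\mathcal L(W)|\ge1/M$. We prove that $\mathcal E$ is nowhere dense.

Suppose that its closure contains a ball. We may take the center $q_0$ to be smooth. The functions $l^{-s}\varrho^{-2}V_l$ are bounded in $C^s(\overline\Omega)$. So for a small fixed $\epsilon>0$ and every $l$ there is $q_1\in\mathcal E$ with
\[
Q_1=Q^0+\epsilon l^{-s}V_l,\qquad\|\varrho^{-2}Q^0-q_0\|_{C^s}\le1/l .
\]
Let $q_2$ be a potential associated with $q_1$ in the definition of $\mathcal E$. The functions $Q^0,Q_1,Q_2,W$ depend on $l$, but the $C^s$ norms of the potentials are bounded, and so is $l_0$. Expanding \eqref{cgo} in Neumann series turns \eqref{aless} into
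\begin{equation}\label{born}
\sum_{i,j\ge0}(-2\lambda)^{-i-j}I_{ij}=0,\qquad I_{ij}=\int_\Cy W\cdot(SQ_1)^iY\cdot(\tilde SQ_2)^jY .
\end{equation}
Each $I_{ij}$ is multilinear in its $i+j+1$ potentials, with norm at most $C^{i+j+1}$ for $\|\cdot\|_*$. By \eqref{born1}, $I_{00}=0$.

Fix an integer $N>s$. Let $J=\chi(D/l)$, where $\chi$ is smooth, equals $1$ near $0$, and is supported in $|\cdot|\le\kappa/(2N+2)$. The operator $J$ is an average over rotations against a rescaled Schwartz kernel whose higher moments vanish. The rotations preserve $t$ and act smoothly on $\overline\Omega$, and $\varrho\cosh t$ is smooth. So Taylor's formula gives
\begin{equation}\label{jackson}
\|(I-J)(\varrho^2q)\|_*\le Cl^{-s}\|q\|_{C^s}.
\end{equation}
If $i+j\le N$ and $J$ is applied to every potential in $I_{ij}$, the result is exponentially small. This follows from (a), because the two factors $Y$ carry frequency more than $\kappa l$ and the potentials can change it by at most $\kappa l/2$. Hence $I_{ij}=O(l^{-s})$ for $i+j\le N$, and \eqref{born} yields
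\begin{equation}\label{second}
I_{10}+I_{01}=O(l^{-s-1})+O(l^{-N})=o(l^{-s}).
\end{equation}
Since $Q_2=Q_1-W$,
\[
I_{10}+I_{01}=\epsilon l^{-s}\int_\Cy WY\,(S+\tilde S)(V_lY)+\int_\Cy WY\big[(S+\tilde S)(Q^0Y)-\tilde S(WY)\big].
\]

The last integral is $o(l^{-s})$. To see this, note that $\|(I-J)Q^0\|_*=o(l^{-s})$, by \eqref{jackson} and the smoothness of $q_0$. Next write $W=JW+l^{-s}H_l$. The functions $H_l$ lie in $\mathcal N$ and are bounded by \eqref{jackson}. They tend to zero in distributions, since their frequencies tend to infinity. By (b), every term containing $H_l$ is $o(l^{-s})$. The term containing only $JW$ and $JQ^0$ is exponentially small.

Therefore \eqref{second} and (c) give $\int W\,(\partial_\theta\phi)\,|Z|^2\to0$. By the equicontinuity of \eqref{avg}, this integral equals $\mathcal L(W)/2\pi+o(1)$. This contradicts $|\mathcal L(W)|\ge1/M$, so $\mathcal E$ is nowhere dense.

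\medskip
\noindent\textbf{Step V.} Let $\Gamma_D,\Gamma_N$ range over a countable base of open sets. Let $a$, $b$, $(e_1,e_2,\kappa)$, $\phi_0$ and $\phi_1$ range over countable dense sets, and let $M$ range over the positive integers. The regular potentials are open and dense in $X^s$. Removing from them all the corresponding sets $\mathcal E$ leaves a residual set $\mathcal G^s$.

Suppose that $q_1\in\mathcal G^s$ and $q_2\in C^s(\overline\Omega)$ have the same data. After shrinking, $\Gamma_D$ and $\Gamma_N$ belong to the base. Then $\mathcal L(W)=0$ for all the chosen parameters. So each continuous function $W_{\phi_0}$ is constant along a dense family of half great circles in $S_+$, hence along all of them, and hence on $S_+$. Thus $W$ depends only on $t$, which means that $\widetilde W$ is radial about the image of $b$.

Keep $a$ fixed and use two different points $b$. Then $\widetilde W$ is invariant under the reflections in two distinct points, so it has a nonzero period. It also decays at infinity. Hence $\widetilde W=0$ and $q_1=q_2$. \qed

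\subsection{Higher-order linearization and proof of Theorem \ref{game}}

We follow the linearization scheme of \cite{LLLS,KU,DLZ}.

\medskip
\noindent\textbf{Step I.} Differentiate $\mathbf\Lambda(\epsilon f,\epsilon g)$ at $\epsilon=0^+$. Every element of $C_c^2(\Gamma_D)$ is a linear combination of nonnegative ones, so the two potentials \eqref{matrix} have the same data. In case (i), Theorem \ref{main} gives $k_1=k_2$, $r_1=r_2$ and $F_1^{(1)}=F_2^{(1)}$. In case (ii) the potentials are diagonal, and Theorem \ref{generic}, applied to each entry, gives the same conclusion.

\medskip
\noindent\textbf{Step II.} Let $i\ge2$, and suppose that the Taylor coefficients of $F_1$ and $F_2$ agree below order $i$. Use the data $(0,\epsilon g)$ with $g\ge0$. Let $m_g$ solve $(-\mu\Delta+r)m_g=0$ with boundary value $g$. The $\epsilon$-derivatives at $0$ of the two solutions agree below order $i$. So $w=\partial_\epsilon^i(u_1-u_2)|_{\epsilon=0}$ satisfies
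\[
(-\mu\Delta+k)w=(F_1^{(i)}-F_2^{(i)})\,m_g^i,\qquad w|_{\partial\Omega}=0,\qquad\dn w|_{\Gamma_N}=0 .
\]
Let $z>0$ solve $(-\mu\Delta+k)z=0$ with nonnegative boundary values supported in $\Gamma_N$. Green's formula gives $\int(F_1^{(i)}-F_2^{(i)})\,m_g^i\,z=0$. Fix a nonzero $g_0\ge0$, so that $m_{g_0}>0$ in $\Omega$, and set $\Xi=(F_1^{(i)}-F_2^{(i)})\,m_{g_0}^{i-2}z$. By polarization,
\[
\int_\Omega\Xi\,m_g\,m_{g'}=0\qquad\text{for all }g,g'\in C_c^2(\Gamma_D).
\]
This says that the regular potentials $\left(\begin{smallmatrix}r/\mu&\Xi\\0&r/\mu\end{smallmatrix}\right)$ and $(r/\mu)I$ have the same data for the pair $(\Gamma_D,\Gamma_D)$. By Theorem \ref{main}(i), $\Xi=0$. So $F_1^{(i)}=F_2^{(i)}$, and induction gives $F_1=F_2$.

\medskip
\noindent\textbf{Step III.} Suppose that the closed convex hulls are disjoint. Take $k=0$, $F=0$ and $r=\mu q_\sigma$, with $q_\sigma$ from the proof of Theorem \ref{main}(ii). Then $u$ does not depend on $\sigma$, and $e^{-u/2\mu}$ is harmonic. It follows that $e^{u/2\mu}m$ solves the Schr\"odinger equation with potential $q_\sigma$. On $\Gamma_N$ we have $u=m=0$, so $\dn m=\Lambda_{q_\sigma}(e^{f/2\mu}g)$ there. This does not depend on $\sigma$, and so $\mathbf\Lambda$ is not injective. \qed

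\end{document}
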